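\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,booktabs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\Up}{\Upsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Jakobson--Naud gap bound]{The Jakobson--Naud spectral gap bound for convex cocompact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
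We prove that an infinite-area convex cocompact hyperbolic surface whose limit set has dimension $\delta>0$ has only finitely many resonances in $\re s\ge\delta/2+\epsilon$, for every $\epsilon>0$. This is the upper bound in the conjecture of Jakobson and Naud. The resonance-free region is uniform over all finite covers, and we show that in this uniform statement $\delta/2$ is optimal. The proof gives the fractal uncertainty principle for the limit set with the best possible exponent.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=\Gamma\backslash\mathbb H^2$ be a hyperbolic surface which is convex cocompact, non-elementary and of infinite area. We normalize its limit set $\Lambda$ to lie in $\R$ and write $\delta\in(0,1)$ for its Hausdorff dimension. The resolvent $(\Delta_X-s(1-s))^{-1}$ continues meromorphically to $\mathbb C$. Its poles are the resonances of $X$, and the rightmost one is $s=\delta$; see \cite{Bor16}. The essential spectral gap is
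\[
g(X):=\inf\{\sigma:\ X\text{ has finitely many resonances with }\re s>\sigma\}.
\]
Jakobson and Naud \cite{JN12} conjectured that $g(X)=\delta/2$, and proved that $g(X)\ge\delta/2-\delta^2$.

Naud \cite{Nau05} showed that $g(X)<\delta$. Using the fractal uncertainty principle of Dyatlov--Zahl \cite{DZ16}, Bourgain and Dyatlov proved that $g(X)<1/2$ \cite{BD18} and that $g(X)\le\delta-\beta_{\rm F}/8$ \cite{BD17}. Here $\beta_{\rm F}\in(0,\delta]$ is the Fourier decay exponent of the Patterson--Sullivan measure, normalized as in \cite{Soa26}. Cohen and Dyatlov \cite{CD26} recently obtained explicit gaps for $\delta$ near $1/2$. At $\delta=1/2$ their gap has width $1/64$, raised to $1/40$ in a revised version.

A parallel line of work bounds the number $M_X(\sigma,T)$ of resonances with $\re s\ge\sigma$ and $|\im s-T|\le1$. The fractal Weyl bound $O(T^\delta)$ of \cite{GLZ} was improved for $\sigma>\delta/2$ by Naud \cite{Nau14}, Dyatlov \cite{Dya19} and Cunningham \cite{Cun26}. Soares \cite{Soa26} then proved
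\begin{equation}\label{eq:soares}
M_X(\sigma,T)\ll T^{\delta-(2+\beta_{\rm F}/\delta)(\sigma-\delta/2)+\epsilon}\quad(\delta/2<\sigma\le\delta),
\qquad
g(X)\le\delta-\frac{\delta\beta_{\rm F}}{4\delta+2\beta_{\rm F}}.
\end{equation}
Even if $\beta_{\rm F}=\delta$, this gives only $g(X)\le5\delta/6$.

We show that $M_X(\sigma,T)$ vanishes for large $T$ in the whole range $\sigma>\delta/2$. Table~\ref{tab} compares this with the earlier bounds.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $\epsilon>0$ there is $T_0=T_0(X,\epsilon)$ such that neither $X$ nor any finite cover of $X$ has a resonance with
\[
\re s\ge\frac\delta2+\epsilon,\qquad|\im s|\ge T_0.
\]
In particular, $g(X)\le\delta/2$.
\end{theorem}

\begin{table}[ht]
\caption{Upper bounds for the essential spectral gap}\label{tab}
\begin{tabular}{l|l}
\toprule
Source&Bound for $g(X)$\\
\midrule
Naud \cite{Nau05}&$<\delta$\\
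Bourgain--Dyatlov \cite{BD18}&$<1/2$\\
Bourgain--Dyatlov \cite{BD17}&$\delta-\beta_{\rm F}/8$\\
Soares \cite{Soa26}&$\delta-\delta\beta_{\rm F}/(4\delta+2\beta_{\rm F})$\\
Cohen--Dyatlov \cite{CD26}, for $\delta=1/2$&$1/2-1/40$\\
Theorem~\ref{thm:main}&$\delta/2$\\
\bottomrule
\end{tabular}
\end{table}

Thus $\delta/2-\delta^2\le g(X)\le\delta/2$. We do not prove the other half of the conjecture, namely that $g(X)\ge\delta/2$ for each individual surface. We do prove that Theorem~\ref{thm:main}, as stated, is sharp for every $X$.

\begin{theorem}\label{thm:sharp}
For every $\sigma_0<\delta/2$ and every $T_0>0$, some finite cover of $X$ has a resonance with $\re s>\sigma_0$ and $|\im s|>T_0$.
\end{theorem}

Let $X_n$ be a uniformly random cover of $X$ of degree $n$. Calder\'on, Magee and Naud \cite[Theorem~1.1]{CMN} proved that, with probability tending to one, $X_n$ has no new resonances in any given compact subset of $\{\re s>\delta/2\}$. Theorem~\ref{thm:main} removes the compactness assumption.

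\begin{cor}
For every $\epsilon>0$, with probability tending to one as $n\to\infty$, the surfaces $X_n$ and $X$ have the same resonances, with multiplicity, in $\{\re s\ge\delta/2+\epsilon\}$.
\end{cor}

The estimate behind Theorem~\ref{thm:main} is a fractal uncertainty principle. Let $\Lambda(\tau)$ be the $\tau$-neighborhood of $\Lambda$ in $\R$.

\begin{theorem}\label{thm:fup}
Let $\Phi$ be real and smooth on an open set $U\subset\R^2$, with $\partial_x\partial_y\Phi\ne0$. For $\chi\in C_c^\infty(U)$ put $\mathcal B_hf(y)=h^{-1/2}\int e^{i\Phi(x,y)/h}\chi(x,y)f(x)\,dx$. Then for every $\epsilon>0$ and $0<h\le\tau\le h^{1/2}$,
\[
\|1_{\Lambda(\tau)}\mathcal B_h1_{\Lambda(\tau)}\|_{L^2\to L^2}\ll(\tau/h)\,h^{\frac{1-\delta}2-\epsilon}.
\]
\end{theorem}

If $\chi$ does not vanish identically on $\Lambda\times\Lambda$, the exponent $(1-\delta)/2$ cannot be improved: test with the indicator of an interval of length $ch$. By \cite[Theorem~3]{DZ16}, Theorem~\ref{thm:fup} also gives a polynomial bound for the cutoff resolvent at high frequency in $\delta/2+\epsilon\le\re s\le1$.

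Section~\ref{sec:prelim} collects the background. In Section~\ref{sec:main} we reduce Theorems~\ref{thm:main} and~\ref{thm:fup} to a norm bound for a family of $r^\delta\times r^\delta$ matrices with unimodular entries. Supposing that the bound fails, we isolate the part of each matrix that carries its largest singular values. We show that any power bound for the rows and columns of this part improves by a fixed amount at a larger scale. After finitely many improvements the part is too small to carry those singular values. The gain arises because, at the larger scale, the columns are product vectors up to a known phase, and for such vectors an average over the derivatives of group elements gives square-root cancellation. Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}.

Several ingredients have earlier sources. The passage from uncertainty principles to gaps is due to Dyatlov--Zahl \cite{DZ16} and Dyatlov--Zworski \cite{DZ20}. The factorization over scales follows the submultiplicativity argument of Dyatlov--Jin \cite{DJ17}. Proposition~\ref{prop:equi} adapts the sum-product argument of \cite{BD17}. Trading an average over a fractal measure for a Lebesgue mean square goes back to Kaufman \cite{Kau80}, and arguing against an extremal exponent is in the spirit of Shmerkin \cite{Shm19}. Section~\ref{sec:sharp} combines the mean-square method of \cite{JN12} with the random covers of \cite{MN20}.

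\subsection{Notation}
We write $f\ll g$ or $f=O(g)$ for $|f|\le Cg$, and $f\asymp g$ for $f\ll g\ll f$. Implied constants may depend on $\Gamma$ and on fixed auxiliary parameters, such as $\epsilon$, the constant $A$ below and numbers of blocks. They never depend on the scales $r,R,h$, on a state or on a representation. Exponents never depend on $A$. Our estimates are trivial at bounded scales, so $r$ and $R$ are assumed large.

A matrix acts by $Mf(\bb)=\sum_\ba M(\ba,\bb)f(\ba)$. Its operator norm is $\|M\|$, and $|M|_*$ is the largest $\ell^2$ norm of a row or a column. The entrywise product is denoted by $\circ$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schottky groups and words}
The group $\Gamma\subset\mathrm{SL}_2(\R)$ may be taken to be a Schottky group \cite[Theorem~15.3]{Bor16}. Thus there are an alphabet of $2m\ge4$ letters paired by $a\mapsto\bar a$, open disks $D_a$ centered on $\R$ with disjoint closures, and free generators $\gamma_a=\gamma_{\bar a}^{-1}$ which map the complement of $D_{\bar a}$ onto $\overline{D_a}$. Put $I_a=\overline{D_a}\cap\R$ and $I=\bigcup_aI_a$.

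All words and concatenations below are reduced. For $\ba=a_1\cdots a_n$ put $\gamma_\ba=\gamma_{a_1}\cdots\gamma_{a_n}$, $\bar\ba=\bar a_n\cdots\bar a_1$ and $I_\ba=\gamma_{a_1\cdots a_{n-1}}(I_{a_n})$. Let $c_\ba$ be the lower left entry of $\gamma_\ba$, and set
\[
x_\ba=\gamma_\ba(\infty)\in I_\ba,\qquad p_\ba=x_{\bar\ba},\qquad\Up_\ba=\Up_{\bar\ba}=c_\ba^{-2}.
\]
Then
\begin{equation}\label{eq:mobius}
\gamma_\ba(z)=x_\ba+\frac{\Up_\ba}{p_\ba-z},\qquad\gamma_\ba'(z)=\frac{\Up_\ba}{(z-p_\ba)^2}.
\end{equation}
The following facts are proved in \cite[\S2]{BD17}.

\begin{lemma}\label{lem:words}
\begin{enumerate}[(i)]
\item $\Up_\ba\asymp|I_\ba|$ and $\Up_{\ba\bb}\asymp\Up_\ba\Up_\bb$. Also $C^{-|\ba|}\le\Up_\ba\le C\theta^{|\ba|}$ for some $\theta<1<C$.
\item If neither of $\ba,\bb$ is a prefix of the other, then $\operatorname{dist}(I_\ba,I_\bb)\gg\max(\Up_\ba,\Up_\bb)$.
\item There are $O(r^\delta)$ words with $\Up_\ba\ge1/r$.
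\end{enumerate}
\end{lemma}

For $p,x\in I$ we write $p\to\ba$ if $p\notin I_{a_1}$, and $\ba\to x$ if $x\notin I_{\bar a_n}$. In the second case $\gamma_\ba x\in I_\ba$. In the first case we put
\[
p^\ba=\gamma_\ba^{-1}(p)\in I_{\bar\ba},\qquad u(p,\ba)=\frac1{p-x_\ba},\qquad\kappa(p,\ba)=(\gamma_\ba^{-1})'(p)=\Up_\ba u(p,\ba)^2,
\]
so that $|u(p,\ba)|\asymp1$. As functions of $x$, the expressions $(p-\gamma_\ba x)^{-1}$ and $u(p,\ba)+\kappa(p,\ba)(p^\ba-x)^{-1}$ have the same pole, residue and value at infinity. Hence they agree, and
\begin{equation}\label{eq:cocycle}
u(p,\ba\bb)=u(p,\ba)+\kappa(p,\ba)\,u(p^\ba,\bb),\qquad\kappa(p,\ba\bb)=\kappa(p,\ba)\,\kappa(p^\ba,\bb).
\end{equation}

\subsection{Block words}
Let $\W(r,A)=\{\ba:A^{-1}\le r\Up_\ba\le A\}$. A \emph{block word at scale $r$} is a tuple $\ba=(\ba_1,\dots,\ba_n)$ of words from $\W(r,A)$ whose concatenation is reduced. We use the same letter for the concatenation, and write $\ba_{\le i}$ and $\ba_{<i}$ for initial segments. Cutting a word of $\W(r^n,A)$ after its shortest prefixes with $\Up\le r^{-i}$, $1\le i<n$, turns it into a block word at scale $r$, with a larger value of $A$.

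A \emph{product family} is a set $\mathcal X_1\times\dots\times\mathcal X_n$ of block words such that the words in each $\mathcal X_i$ have the same length, first letter and last letter. By Lemma~\ref{lem:words}, in a product family at scale $r$,
\begin{equation}\label{eq:sep}
\operatorname{dist}(I_\ba,I_{\ba'})\gg r^{-i}\quad\text{if $\ba,\ba'$ differ in one of their first $i$ blocks.}
\end{equation}
The same holds for $I_{\bar\ba},I_{\bar\ba'}$ and the last $i$ blocks.

\subsection{Twisted zeta functions}\label{sec:zeta}
For a finite-dimensional unitary representation $(\varrho,V)$ of $\Gamma$, the operator
\[
\mathcal L_{s,\varrho}f(z)=\sum_{a\ne\bar b}\gamma_a'(z)^s\varrho(\gamma_a)^{-1}f(\gamma_az),\qquad z\in D_b,
\]
is of trace class on the $V$-valued Bergman space of $\bigcup_bD_b$. We use the following facts about the entire function $Z(s,\varrho)=\det(1-\mathcal L_{s,\varrho})$; see \cite[Chapters~10 and~15]{Bor16}, \cite{JNS20} and \cite[\S4]{MN20}. For $\re s>\delta$ it has no zeros, and
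\begin{equation}\label{eq:euler}
\log Z(s,\varrho)=-\sum_\gamma\sum_{k\ge1}\frac{\tr\varrho(\gamma^k)}k\,\frac{e^{-sk\ell(\gamma)}}{1-e^{-k\ell(\gamma)}},
\end{equation}
where $\gamma$ runs over primitive conjugacy classes and $\ell(\gamma)$ is the translation length. It is multiplicative under direct sums. In $\re s>0$, the resonances of a finite cover $\Gamma'\backslash\mathbb H^2$ are the zeros of $Z(s,\varrho)$ for the permutation representation on $\Gamma/\Gamma'$. Finally,
\begin{equation}\label{eq:growth}
\log|Z(s,\varrho)|\le C(1+|s|^2)\dim V.
\end{equation}
Indeed, $\mathcal L_{s,\varrho}$ factors through restriction to smaller disks, so its $j$-th singular value is at most $\exp(C(1+|s|)-cj/\dim V)$, and Weyl's inequality applies.

\subsection{Two lemmas on matrices}

\begin{lemma}\label{lem:schur}
Let $F$ be smooth near a compact set $U\times U'\subset\R^d\times\R^{d'}$, and let $S(\ba,\bb)=F(v_\ba,v'_\bb)$ with $v_\ba\in U$ and $v'_\bb\in U'$. Then $\|S\circ M\|\le C\|M\|$ for all $M$, where $C$ depends only on the neighborhood and on bounds for finitely many derivatives of $F$ there.
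\end{lemma}

\begin{proof}
Cut $F$ off and expand it in an absolutely convergent Fourier series. Each exponential multiplies the rows and columns of $M$ by unimodular numbers.
\end{proof}

\begin{lemma}\label{lem:fft}
Let $\ba$ and $\bb$ range over finite sets of $n$-tuples, and let
\[
K(\ba,\bb)=\prod_{i+j\le n+1}K_{ij}(\ba_{\le i},\bb_{\le j}),\qquad|K_{ij}|=1\ \text{ if }i+j\le n.
\]
For $i+j=n+1$ and fixed $\ba_{<i},\bb_{<j}$, call the matrix $(\ba_i,\bb_j)\mapsto K_{ij}$ a \emph{$j$-th gate}. Then $K=G_n\cdots G_1$, where $\|G_j\|$ is the largest norm of a $j$-th gate.
\end{lemma}

\begin{proof}
For $i=n+1-j$, let $G_j$ map functions of $(\ba_{\le i},\bb_{<j})$ to functions of $(\ba_{<i},\bb_{\le j})$ by
\begin{equation}\label{eq:G}
G_jf(\ba_{<i},\bb_{\le j})=\Big(\prod_{i'<i}K_{i'j}\Big)\sum_{\ba_i}K_{ij}\,f(\ba_{\le i},\bb_{<j}).
\end{equation}
This is the direct sum of the $j$-th gates followed by a diagonal unitary. Composing these maps gives $K$.
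\end{proof}

\subsection{The sum-product estimate}
We use Bourgain's theorem on multiplicative convolutions \cite{Bou10} in the following form; see \cite[Proposition~3.2]{BD17}, or \cite{OSS} for a sharper version.

\begin{theorem}\label{thm:sp}
For each $s_0\in(0,1)$ there are $l\in\mathbb N$ and $\epsilon_0>0$ with the following property. Let $C_0\ge1$ and $|\Theta|\ge1$. Let $\mu_1,\dots,\mu_l$ be measures on $[C_0^{-1},C_0]$ of mass at most one, such that $\mu_i(J)\le C_0|J|^{s_0}$ for all intervals with $|\Theta|^{-1}\le|J|\le|\Theta|^{-\epsilon_0}$. Then
\[
\Big|\int e^{i\Theta z_1\cdots z_l}\,d\mu_1(z_1)\cdots d\mu_l(z_l)\Big|\le C(s_0,C_0)\,|\Theta|^{-\epsilon_0}.
\]
\end{theorem}

\section{Proof of the main theorem}\label{sec:main}

Theorems~\ref{thm:main} and~\ref{thm:fup} both follow from one matrix estimate.

\begin{prop}\label{prop:norm}
Let $J,J'$ be compact intervals, and let $\Phi$ be real and smooth near $J\times J'$ with $\partial_x\partial_y\Phi\ne0$. For all $A\ge1$ and $\epsilon>0$, the matrix
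\[
\big(e^{iR\Phi(x_\ba,x_\bb)}\big),\qquad\ba,\bb\in\W(R,A),\quad x_\ba\in J,\quad x_\bb\in J',
\]
has norm $O(R^{\delta/2+\epsilon})$. The bound is uniform over small translates of $\Phi$.
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
Let $s=\sigma+it$ with $\delta/2+2\epsilon\le\sigma\le\delta$, and let $\mathcal L_{s,\varrho}f=f$. By \S\ref{sec:zeta}, it suffices to show that $f=0$ once $|t|$ exceeds a bound independent of $\varrho$.

Put $h=1/|t|$ and $\tau=h/B$, where $B$ is a large constant. Let $Y$ be the set of words with $\Up_\ba\le\tau$ which have no proper suffix with this property. Then $Y\subset\W(|t|,A)$ for some $A=A(B)$. Substituting the equation $f=\mathcal L_{s,\varrho}f$ into itself until every word lies in $Y$, as in \cite{DZ20}, gives
\begin{equation}\label{eq:refined}
f(z)=\sum_{\ba\in Y,\ p_\ba\notin I_b}\gamma_\ba'(z)^s\varrho(\gamma_\ba)^{-1}f(\gamma_\ba z),\qquad z\in D_b.
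\end{equation}
For $\ba\in Y$ the disk $|z-x_\ba|\le h$ lies in $D_{a_1}$. Let $F(\ba)$ be the maximum of $\|f\|$ on this disk, attained at $z_\ba=x_\ba+h\zeta_\ba$. Write $f(z)=\sum_kf_k(\ba)((z-x_\ba)/h)^k$ there, so that $\|f_k(\ba)\|\le F(\ba)$. For large $B$, the point $\gamma_\ba z$ in \eqref{eq:refined} lies within $h/2$ of $x_\ba$. By \eqref{eq:mobius},
\[
f(z_\bb)=\sum_{k\ge0}\sum_\ba T_k(\ba,\bb)v_k(\ba),\qquad v_k(\ba)=\Up_\ba^s(\Up_\ba/h)^k\varrho(\gamma_\ba)^{-1}f_k(\ba).
\]
Here $T_k(\ba,\bb)=0$ if $p_\ba$ and $x_\bb$ lie in the same interval $I_b$, and otherwise
\[
T_k(\ba,\bb)=|x_\bb-p_\ba|^{-2it}\cdot|x_\bb-p_\ba|^{-2\sigma}\Big(1+\frac{h\zeta_\bb}{x_\bb-p_\ba}\Big)^{-2s}\cdot(p_\ba-z_\bb)^{-k}.
\]
Since $p_\ba=x_{\bar\ba}$, Proposition~\ref{prop:norm} applies to the first factor on each rectangle $I_a\times I_b$ with $a\ne b$. Since $h|s|\ll1$, Lemma~\ref{lem:schur} applies uniformly to the second factor and to $(p_\ba-z_\bb)^{-1}$. Hence $\|T_k\|\ll C_1^k|t|^{\delta/2+\epsilon}$, with $C_1$ independent of $B$. The same bound holds on $V$-valued vectors.

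Take $B\ge2C_1$. As $\|v_k(\ba)\|\le\tau^\sigma B^{-k}F(\ba)$, we obtain
\[
\|F\|_{\ell^2}\ll|t|^{\delta/2+\epsilon-\sigma}\|F\|_{\ell^2}\le|t|^{-\epsilon}\|F\|_{\ell^2}.
\]
So $F=0$ for large $|t|$, and then $f=0$ by \eqref{eq:refined}.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{thm:fup}]
By a partition of unity, assume that $\chi$ is supported in the interior of a rectangle $J\times J'\subset U$. For a suitable $A$, partition $\Lambda(\tau)$ into measurable sets $U_\ba\subset x_\ba+[-C\tau,C\tau]$ with $\ba\in\W(1/h,A)$. For $f$ supported in $\Lambda(\tau)$ put $f_v(\ba)=(1_{U_\ba}f)(x_\ba+v)$, so that $\int\|f_v\|_{\ell^2}^2\,dv=\|f\|^2$. For $|v|,|v'|\le C\tau$, the matrix with entries $(e^{i\Phi/h}\chi)(x_\ba+v,x_\bb+v')$ has norm $O(h^{-\delta/2-\epsilon})$, by Proposition~\ref{prop:norm} and Lemma~\ref{lem:schur}. If $f,g$ are supported in $\Lambda(\tau)$, then
\[
|\langle\mathcal B_hf,g\rangle|\ll h^{-\frac{1+\delta}2-\epsilon}\iint\|f_v\|\,\|g_{v'}\|\,dv\,dv'\ll\tau h^{-\frac{1+\delta}2-\epsilon}\|f\|\,\|g\|.\qedhere
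\]
\end{proof}

\subsection{Reduction to a bilinear model}
A \emph{state} is a triple $\omega=(\lambda,p,q)\in[A^{-1},A]\times I\times I$. Define
\[
E_r^\omega(\ba,\bb)=\exp\big(i\lambda r\,u(p,\ba)\,u(q,\bb)\big),\qquad\ba,\bb\in\W(r,A),\quad p\to\ba,\quad q\to\bb.
\]
Increasing $A$ only enlarges this matrix. Let $\alpha$ be the infimum of the exponents $\alpha'$ such that, for every $A$, we have $\|E_r^\omega\|\ll r^{\alpha'}$ uniformly in $r$ and $\omega$.

\begin{prop}\label{prop:model}
We have $\alpha\le\delta/2$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:norm}, assuming Proposition~\ref{prop:model}]
Write $R=r^n$ with $n$ a large constant, and cut the words into $n$ blocks. At the cost of a factor $O(r^2)$ in the norm, we fix $\ba_1$ and $\bb_1$. Put $x_i=x_{\ba_{\le i}}$ and $y_j=x_{\bb_{\le j}}$, with $x_0=x_1$ and $y_0=y_1$. These points lie within $O(1/r)$ of $J$ and $J'$, respectively. By \eqref{eq:mobius},
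\[
x_i-x_{i-1}=\Up_{\ba_{<i}}u(p_{\ba_{<i}},\ba_i)=O(r^{1-i})\qquad(i\ge2),
\]
and similarly for $y_j$. Up to terms depending on only one of the words, $\Phi(x_n,y_n)$ is the sum of
\[
\Phi_{ij}=\int_{x_{i-1}}^{x_i}\int_{y_{j-1}}^{y_j}\partial_x\partial_y\Phi=(x_i-x_{i-1})(y_j-y_{j-1})\,G(x_{i-1},x_i,y_{j-1},y_j),
\]
where $G$ is smooth. If $i+j\ge n+2$, then $r^{i-1}(x_i-x_{i-1})$ and $r^{n+1-i}(y_j-y_{j-1})$ are bounded, so Lemma~\ref{lem:schur} lets us discard $e^{iR\Phi_{ij}}$. We apply Lemma~\ref{lem:fft} to the remaining factors.

If $i+j=n+1$ and $i,j\ge3$, then
\[
R\Phi_{ij}=\lambda r\,u(p_{\ba_{<i}},\ba_i)\,u(p_{\bb_{<j}},\bb_j)+O(1/r),
\]
where $\lambda=r^{n-1}\Up_{\ba_{<i}}\Up_{\bb_{<j}}\partial_x\partial_y\Phi(x_{i-1},y_{j-1})$ satisfies $|\lambda|\asymp1$. Such a gate differs from a submatrix of some $E_r^\omega$, or of its complex conjugate, by $O(r^{\delta-1})$ in Hilbert--Schmidt norm. Its norm is therefore $O(r^{\delta/2+\epsilon})$. For the other four values of $j$ we use the trivial bound $O(r^\delta)$. The total is $O(R^{\delta/2+\epsilon+6/n})$, which suffices.
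\end{proof}

\subsection{The self-improving property}
For the rest of this section we suppose that $\alpha>\delta/2$, and write
\[
\alpha=\delta/2+2\beta,\qquad\beta>0.
\]
We say that $\mathsf P(c)$ \emph{holds} if there is $\eta\in(0,\alpha)$ such that, for every $A$, $r$ and $\omega$,
\[
E_r^\omega=E'+E'',\qquad\|E'\|\ll r^{\alpha-\eta},\qquad|E''|_*\ll r^c.
\]
Since $E_r^\omega$ has unimodular entries, we can write $E''=W\circ E_r^\omega$ with $|W|_*\ll r^c$.

\begin{prop}\label{prop:improve}
There is an integer $k=k(\beta)$ such that $\mathsf P(c)$ implies $\mathsf P(c-1/k)$ for all $0<c\le\delta/2$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:model}, assuming Proposition~\ref{prop:improve}]
The property $\mathsf P(\delta/2)$ holds with $E'=0$. After finitely many steps we obtain $\mathsf P(0)$. Then $E''$ has Hilbert--Schmidt norm $O(r^{\delta/2})$, so $\|E_r^\omega\|\ll r^{\alpha-\eta}+r^{\delta/2}$ for every $A$. This contradicts the definition of $\alpha$.
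\end{proof}

To prove Proposition~\ref{prop:improve} we factor the model over scales. Let $\ba,\bb$ have $n$ blocks at scale $r$, with $p\to\ba$ and $q\to\bb$. By \eqref{eq:cocycle},
\[
u(p,\ba)=\sum_{i=1}^n\xi_i,\qquad\xi_i=\kappa(p,\ba_{<i})\,u(p^{\ba_{<i}},\ba_i)=O(r^{1-i}),
\]
where $\kappa(p,\emptyset)=1$ and $p^\emptyset=p$. Likewise $u(q,\bb)=\sum_j\zeta_j$. Hence
\begin{equation}\label{eq:SK}
\exp\big(i\lambda r^nu(p,\ba)u(q,\bb)\big)=S(\ba,\bb)K(\ba,\bb),\qquad K=\exp\Big(i\lambda r^n\sum_{i+j\le n+1}\xi_i\zeta_j\Big).
\end{equation}
The factor $S$ collects the terms with $i+j\ge n+2$. It is unimodular, and $\|S\circ M\|\ll\|M\|$ for all $M$ by Lemma~\ref{lem:schur}. The matrix $K$ has the form required in Lemma~\ref{lem:fft}. Each $j$-th gate is a submatrix of $E_r^{\omega_j}$, where
\begin{equation}\label{eq:state}
\omega_j=\big(\lambda r^{n-1}\kappa(p,\ba_{<i})\kappa(q,\bb_{<j}),\ p^{\ba_{<i}},\ q^{\bb_{<j}}\big),\qquad i=n+1-j.
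\end{equation}
The first entry is $\asymp1$, so $\omega_j$ is a state for a larger $A$.

Suppose that each $j$-th gate $E$ is assigned a matrix $W_j$, which may depend on $\ba_{<i}$ and $\bb_{<j}$, such that $\|E-W_j\circ E\|\ll r^{\alpha-\eta}$. Put $\mathbf W(\ba,\bb)=\prod_jW_j(\ba_{n+1-j},\bb_j)$. Both $E$ and $W_j\circ E$ have norm $O(r^{\alpha+\epsilon})$ for every $\epsilon>0$. Writing $1-\prod_jW_j=\sum_jW_1\cdots W_{j-1}(1-W_j)$ entrywise and applying Lemma~\ref{lem:fft} to each term, we get
\begin{equation}\label{eq:tele}
\|K-\mathbf W\circ K\|\ll r^{n\alpha-\eta/2}.
\end{equation}

Our first use of this shows that a single multiplier serves a large ball of states.

\begin{lemma}\label{lem:stable}
Assume $\mathsf P(c)$ with $0<c\le\delta/2$, and let $L\in\mathbb N$. There is $\eta'\in(0,\alpha)$ with the following property. For every $A$, $R$ and every state $\omega^0$ there is a matrix $W$ with
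\begin{equation}\label{eq:W}
|W|_*\ll R^c,\qquad\max_{\ba,\bb}|W(\ba,\bb)|\le R^{c-\beta},
\end{equation}
such that $\|E_R^\omega-W\circ E_R^\omega\|\ll R^{\alpha-\eta'}$ for all states with $|\omega-\omega^0|\le R^{-2/L}$.
\end{lemma}

\begin{proof}
Put $r=R^{1/L}$ and cut the words into $L$ blocks. Let $W_j$ be the multiplier that $\mathsf P(c)$ provides for the gate state $\omega_j^0$ obtained from $\omega^0$ by \eqref{eq:state}. The maps $p\mapsto p^\ba$ and $p\mapsto\log\kappa(p,\ba)$ have bounded derivatives, so $|\omega_j-\omega_j^0|\ll r^{-2}$. The entries of $E_r^{\omega_j}$ and $E_r^{\omega_j^0}$ thus differ by $O(1/r)$. The matrix with entries $1-W_j$ has Hilbert--Schmidt norm $O(r^\delta)$. It follows that
\[
\|E_r^{\omega_j}-W_j\circ E_r^{\omega_j}\|\ll r^{\alpha-\eta}+r^{\delta-1}\ll r^{\alpha-\eta}.
\]
By \eqref{eq:SK} and \eqref{eq:tele}, $\|E_R^\omega-\mathbf W\circ E_R^\omega\|\ll R^{\alpha-\eta/(2L)}$. The matrix $\mathbf W$ depends only on $\omega^0$. Summing $|\mathbf W(\ba,\bb)|^2$ over the blocks of either word, from the last block to the first, gives $|\mathbf W|_*\ll R^c$.

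In each row or column of $\mathbf W$, the entries of modulus greater than $R^{c-\beta}$ have total modulus at most $R^{\beta-c}|\mathbf W|_*^2\ll R^{\alpha-\beta}$. By Schur's test, replacing them by zero changes $\mathbf W\circ E_R^\omega$ by $O(R^{\alpha-\beta})$ in norm. The resulting matrix is $W$, and $\eta'=\min(\eta/(2L),\beta)$.
\end{proof}

\subsection{Equidistribution of derivatives}
This is the only place where the nonlinearity of $\Gamma$ is needed. For $q\to\bb\to x$ put
\[
\phi(q,\bb,x)=\log\frac{\gamma_\bb'(x)}{(q-\gamma_\bb x)^2}=\log\Up_\bb+O(1).
\]
For $q,x$ in different intervals $I_a$ put $\phi(q,\emptyset,x)=-2\log|q-x|$. The chain rule and the identity $(\gamma y-\gamma y')^2=\gamma'(y)\gamma'(y')(y-y')^2$ give
\begin{equation}\label{eq:phi1}
\phi(q,\bc\bw\be,x)=\log\kappa(q,\bc)+\phi(q^\bc,\bw,\gamma_\be x)+\log\gamma_\be'(x).
\end{equation}
By \eqref{eq:mobius}, $\phi(q,\bs,x)=\log\Up_\bs-2\log|q-x_\bs|-2\log|x-p_\bs|+O(\Up_\bs)$. Inserting this in \eqref{eq:phi1} yields
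\begin{equation}\label{eq:phi2}
\phi(q,\bc\bs\be,x)=\phi(q,\bc,x_\bs)+\log\Up_\bs+\phi(p_\bs,\be,x)+O(\Up_\bs).
\end{equation}
Differentiation gives $\partial_q\partial_x\phi=-2e^\phi$. Suppose that $\bc,\bc'$ have the same last letter and $\be,\be'$ the same first letter. Omitting $q$ and $x$ from the notation, we obtain from \eqref{eq:phi1}
\begin{equation}\label{eq:Delta}
\Delta:=\phi(\bc\bw\be)-\phi(\bc'\bw\be)-\phi(\bc\bw\be')+\phi(\bc'\bw\be')
=-2\int_{q^{\bc'}}^{q^\bc}\int_{\gamma_{\be'}x}^{\gamma_\be x}e^{\phi(v,\bw,y)}\,dy\,dv.
\end{equation}

\begin{prop}\label{prop:equi}
There is $H=H(\beta)\in\mathbb N$ such that for each $d\in\mathbb N$ there is $n=n(\beta,d)$ with the following property. Let $\nu=\nu_1\times\dots\times\nu_n$ be a measure on a product family at scale $R$, where each $\nu_j$ has mass at most $1$ and atoms at most $R^{-\beta}$. Suppose that $q\to\bb\to x$ on this family. Then for every interval $J$ of length $R^{-d}$,
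\[
\nu\{\bb:\phi(q,\bb,x)\in J\}\ll R^{H-d}.
\]
\end{prop}

\begin{proof}
We also write $\nu$ for the product measure on any run of consecutive blocks, and on several independent copies of runs. By \eqref{eq:sep}, for runs with at least $i$ blocks,
\begin{equation}\label{eq:frost}
\nu\{|\gamma_\be x-\gamma_{\be'}x|\le R^{-i-1/2}\}\le R^{-\beta i},\qquad\nu\{|q^\bc-q^{\bc'}|\le R^{-i-1/2}\}\le R^{-\beta i}.
\end{equation}
Steps 1 and 2 apply to any run, uniformly in the admissible points $q$ and $x$.

\emph{Step 1: non-concentration.} We claim that for a run $\bt$ of $2n_0$ blocks,
\begin{equation}\label{eq:nonconc}
\nu\{\bt:\phi(q,\bt,x)\in J\}\ll|J|^{\beta/16}\qquad\text{if }R^{-2n_0}\le|J|\le R^{-8}.
\end{equation}
Split $\bt=\bc\be$ into halves. By two applications of Cauchy--Schwarz, the fourth power of the left side is at most the measure of the set of $(\bc,\bc',\be,\be')$ for which all four values of $\phi$ lie in $J$. On this set, \eqref{eq:Delta} with $\bw=\emptyset$ gives
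\[
|q^\bc-q^{\bc'}|\,|\gamma_\be x-\gamma_{\be'}x|\ll|J|.
\]
So one of the two factors is $O(|J|^{1/2})$. Write $|J|=R^{-y}$ and apply \eqref{eq:frost} with $i=\lfloor y/2\rfloor-1\ge y/4$. This proves \eqref{eq:nonconc}.

\emph{Step 2: some Fourier decay.} We claim that there are $H$ and $\epsilon_1>0$, depending only on $\beta$, such that if $N\ge H$, $R^N\le|\xi|\le R^{N+1}$ and the run $\bb$ has at least $2N$ blocks, then
\begin{equation}\label{eq:decay}
\Big|\int e^{i\xi\phi(q,\bb,x)}\,d\nu(\bb)\Big|\ll|\xi|^{-\epsilon_1}.
\end{equation}
Take $l$ and $\epsilon_0$ from Theorem~\ref{thm:sp} with $s_0=\beta/16$. Put $n_0=4\lfloor N/(16l+12)\rfloor$, and choose $H$ so that $n_0\ge\max(8,20/\epsilon_0)$ for $N\ge H$. Write $\bb=\bc\bw\be$, where $\bc$ has $n_0$ blocks and $\bw$ has $N-n_0$ blocks. Since $(4l+3)n_0\le N$, we can write
\[
\bw=\bs_0\bt_1\bs_1\cdots\bt_l\bs_l,
\]
where each $\bt_i$ has $2n_0$ blocks and each $\bs_i$ has at least $2n_0$ blocks.

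By Cauchy--Schwarz in $\bc$ and in $\be$, and H\"older's inequality in $\bw$, the fourth power of the left side of \eqref{eq:decay} is at most $\int e^{i\xi\Delta}\,d\nu(\bc,\bc',\bw,\be,\be')$. By \eqref{eq:frost}, outside a set of measure $2R^{-\beta(n_0/4-1)}$, both $|q^\bc-q^{\bc'}|$ and $|\gamma_\be x-\gamma_{\be'}x|$ exceed $R^{-n_0/4}$. Fix such $\bc,\bc',\be,\be'$, and fix all the $\bs_i$. Applying \eqref{eq:phi2} at each $\bs_i$ gives
\[
e^{\phi(v,\bw,y)}=\frac{R^{-2n_0l}\,\Up_{\bs_0}\cdots\Up_{\bs_l}}{(v-x_{\bs_0})^2(y-p_{\bs_l})^2}\;z_1\cdots z_l\,\big(1+O(R^{-2n_0})\big),
\]
where $z_i=R^{2n_0}e^{\phi(p_{\bs_{i-1}},\bt_i,x_{\bs_i})}\asymp1$ depends only on $\bt_i$. By \eqref{eq:Delta},
\[
\xi\Delta=\Theta z_1\cdots z_l+O(R^{1-n_0}),\qquad R^{n_0/2}\ll|\Theta|\ll R^{n_0+1},
\]
with $\Theta$ independent of the $\bt_i$. The range $[|\Theta|^{-1},|\Theta|^{-\epsilon_0}]$ lies in $[R^{-2n_0},R^{-8}]$. So by \eqref{eq:nonconc}, the laws of the $z_i$ satisfy the hypothesis of Theorem~\ref{thm:sp}. Altogether the fourth power is
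\[
\ll R^{-\beta(n_0/4-1)}+R^{1-n_0}+R^{-\epsilon_0n_0/2}.
\]
Since $n_0$ is at least a fixed multiple of $N+1$, this proves \eqref{eq:decay}.

\emph{Step 3: amplification.} Let $n=2d(2\lceil1/\epsilon_1\rceil-1)$. Divide $\bb$ into runs of $2d$ blocks and fix the even-numbered runs. By \eqref{eq:phi2}, $\phi(q,\bb,x)$ is then a constant, plus a sum of $\lceil1/\epsilon_1\rceil$ independent terms of the form treated in Step~2, plus $O(R^{-2d})$. Hence
\[
\Big|\int e^{i\xi\phi}\,d\nu\Big|\ll|\xi|^{-1}+|\xi|R^{-2d}\ll|\xi|^{-1}\qquad(R^H\le|\xi|\le R^d).
\]
Majorizing $1_J$ by a Fej\'er kernel, we conclude that
\[
\nu\{\phi\in J\}\ll R^{-d}\int_{|\xi|\le R^d}\Big|\int e^{i\xi\phi}\,d\nu\Big|\,d\xi\ll R^{-d}(R^H+\log R).\qedhere
\]
\end{proof}

\subsection{Square-root cancellation for product weights}
It is essential that $H$ does not depend on $d$. We now fix
\[
d=\Big\lceil\frac{H+12}{4\beta}\Big\rceil,\qquad n=n(\beta,d),\qquad k=n+3d.
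\]

\begin{prop}\label{prop:column}
Let $0<c\le\delta/2$. Let $K$ be the matrix \eqref{eq:SK} with $k$ blocks at scale $R$, restricted to product families $\mathcal X$ and $\mathcal Y$. For $1\le j\le k$, let $W_j$ be a single matrix on $\mathcal X_{k+1-j}\times\mathcal Y_j$ satisfying \eqref{eq:W}. Suppose that all gates of
\[
M(\ba,\bb)=K(\ba,\bb)\prod_{j=1}^kW_j(\ba_{k+1-j},\bb_j)
\]
have norm $O(R^{\alpha+1/k})$. Then
\[
|M^*M|_*+|MM^*|_*\ll R^{k(\alpha+c)-4}.
\]
\end{prop}

\begin{proof}
The transpose of $M$ satisfies the same hypotheses. So it suffices to bound $\|M^*Me_\ba\|$ for a fixed basis vector $e_\ba$. By Lemma~\ref{lem:fft}, $M=M_2M_1$ with $M_1=G_{k-d}\cdots G_1$ and $M_2=G_k\cdots G_{k-d+1}$, and
\begin{equation}\label{eq:M1}
\|M^*Me_\ba\|\ll R^{(k-d)\alpha+1}\,\|M_2^*M_2M_1e_\ba\|.
\end{equation}

\emph{Step 1: an explicit formula.} Put $\bc=\ba_{\le d}$. Write $\bb=(\bb^-,\be)$, where $\be$ consists of the last $d$ blocks. By \eqref{eq:G}, $M_1e_\ba$ is supported on the pairs $(\bc,\bb^-)$, where its squared modulus is
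\[
\prod_{j\le k-d}|W_j(\ba_{k+1-j},\bb_j)|^2=(CR^{2c})^{k-d}\,\nu(\bb^-).
\]
By \eqref{eq:W}, for a suitable $C\ge1$ this defines a product measure $\nu$ whose factors have mass at most $1$ and atoms at most $R^{-\beta}$.

The operator $M_2$ is a direct sum over $\bb^-$. By \eqref{eq:G} and \eqref{eq:cocycle}, the summand indexed by $\bb^-$ has entries
\[
w(\bc',\be)\,e^{iz\Psi(\bc',\be;\,q^{\bb^-})},\qquad w(\bc',\be)=\prod_{i=1}^dW_{k+1-i}(\bc_i',\be_{d+1-i}).
\]
Here $z=\lambda R^{k-d}\kappa(q,\bb^-)\asymp1$, and $\Psi(\bc',\be;v)$ is the phase of \eqref{eq:SK} with $d$ blocks and state $(1,p,v)$. Thus
\begin{equation}\label{eq:Psi}
\Psi(\bc',\be;v)=R^du(p,\bc')u(v,\be)+O(1),\qquad\partial_v\Psi=O(R^d).
\end{equation}
Put
\[
Q_{\bc'}(z,v)=\sum_\be\overline{w(\bc',\be)}\,w(\bc,\be)\,e^{iz\theta_\be},\qquad\theta_\be=\Psi(\bc,\be;v)-\Psi(\bc',\be;v).
\]
We then have
\begin{equation}\label{eq:M2}
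\|M_2^*M_2M_1e_\ba\|^2\ll R^{2c(k-d)}\int\sum_{\bc'}|Q_{\bc'}(z,q^{\bb^-})|^2\,d\nu(\bb^-).
\end{equation}

\emph{Step 2: averaging over $z$.} Write $\bb^-=\bb^\circ\bs$, where $\bb^\circ$ has $n$ blocks and $\bs$ has $2d$ blocks, and fix $\bs$. Since $|q^{\bb^-}-p_\bs|\ll R^{-2d}$, replacing $q^{\bb^-}$ by $v=p_\bs$ changes each $Q_{\bc'}$ by
\[
\ll R^{-d}\sum_\be|w(\bc',\be)w(\bc,\be)|\ll R^{2cd-d}.
\]
There are $O(R^{\delta d})$ choices of $\bc'$, so the squares of these errors sum to $O(R^{4cd})$.

By \eqref{eq:cocycle} and \eqref{eq:phi1}, $\kappa(q,\bb^-)=\Up_\bs e^{\phi(q,\bb^\circ,x_\bs)}$. By Proposition~\ref{prop:equi}, the law of $z$ under $\nu(\bb^\circ)$ therefore gives mass $O(R^{H-d})$ to each interval of length $R^{-d}$. On such an interval, a function $Q$ satisfies $\sup|Q|^2\ll R^d\int(|Q|^2+R^{-2d}|Q'|^2)$. We sum over the intervals and majorize the bounded range of $z$ by a non-negative function with Fourier support in $[-1,1]$. As $|\theta_\be|\ll R^d$, this gives
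\begin{equation}\label{eq:sieve}
\int\sum_{\bc'}|Q_{\bc'}(z,p_\bs)|^2\,d\nu(\bb^\circ)\ll R^H\sum_{\bc'}\sum_{|\theta_\be-\theta_{\be'}|\le1}|w(\bc,\be)w(\bc',\be)w(\bc,\be')w(\bc',\be')|.
\end{equation}

\emph{Step 3: the near-diagonal terms.} By \eqref{eq:Psi}, the condition $|\theta_\be-\theta_{\be'}|\le1$ implies
\[
|x_\bc-x_{\bc'}|\,|x_\be-x_{\be'}|\ll R^{-d}.
\]
Suppose that $\bc'$ agrees with $\bc$ in exactly the first $i_0$ blocks. If $i_0\le d-3$, then \eqref{eq:sep} forces $\be$ and $\be'$ to agree in their first $d-i_0-2$ blocks. So in all cases
\[
\bc_i'=\bc_i\quad(i\le i_0),\qquad\be_{d+1-i}=\be'_{d+1-i}\quad(i\ge i_0+3).
\]
For each $i_0$ we keep only these constraints. The sum in \eqref{eq:sieve} then factors over $i$. Write $W=W_{k+1-i}$, and let $x,y$ denote single blocks. For $i\le i_0$ the factor is
\[
\Big(\sum_y|W(\bc_i,y)|^2\Big)^2\ll R^{4c}.
\]
For $i\ge i_0+3$ it is
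\[
\sum_y|W(\bc_i,y)|^2\sum_x|W(x,y)|^2\ll R^{4c}.
\]
For the at most two remaining values of $i$ it is
\[
\sum_x\Big(\sum_y|W(\bc_i,y)W(x,y)|\Big)^2\ll R^{4c+\delta}.
\]
Hence \eqref{eq:sieve} is $O(R^{4cd+H+2})$.

Integrating over $\bs$ and returning to \eqref{eq:M2} and \eqref{eq:M1}, we find
\[
\|M^*Me_\ba\|\ll R^{k(\alpha+c)-d(\alpha-c)+H/2+2}.
\]
Finally, $d(\alpha-c)\ge2\beta d\ge H/2+6$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:improve}}
Assume $\mathsf P(c)$, and let $L=20k$. We decompose $E_{R^k}^\omega$. It is a submatrix of the matrix $S\circ K$ in \eqref{eq:SK}, indexed by all admissible block words with $k$ blocks at scale $R$. So it suffices to decompose $S\circ K$.

Divide the possible blocks $\ba$ into \emph{classes}, according to their length, their first and last letters, and the cube of a grid of side $R^{-3/L}$ that contains $(R\Up_\ba,x_\ba,p_\ba)$. There are $O(R^{9/L}\log R)$ classes, hence at most $R^{10/L}$. We have
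\[
p^{\ba_{\le i}}=p_{\ba_i}+O(R^{-1}),\qquad\kappa(p,\ba_{\le i})=\kappa(p,\ba_{<i})\,\frac{\Up_{\ba_i}}{(p^{\ba_{<i}}-x_{\ba_i})^2}.
\]
Therefore the gate state $\omega_j$ in \eqref{eq:state} is determined, up to $O(R^{-3/L})$, by the classes of the blocks in $\ba_{<i}$ and $\bb_{<j}$. By Lemma~\ref{lem:stable}, we can assign to each $j$-th gate $E$ a multiplier $W_j$ which depends only on those classes, satisfies \eqref{eq:W}, and has $\|E-W_j\circ E\|\ll R^{\alpha-\eta'}$. By \eqref{eq:tele},
\begin{equation}\label{eq:err}
\|K-\mathbf W\circ K\|\ll R^{k\alpha-\eta'/2}.
\end{equation}

Prescribing the classes of all $2k$ blocks cuts $\mathbf W\circ K$ into at most $R^{20k/L}=R$ submatrices $M$. Each is indexed by two product families, and on it each $W_j$ is a single matrix. So Proposition~\ref{prop:column} applies to $M$. Split the singular value decomposition of $M$ as $M=M'+M''$, where $M''$ contains the singular values greater than $\Sigma=R^{k\alpha-2}$. Then $\|M'\|\le\Sigma$, and
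\[
M''^*M''\le\Sigma^{-2}(M^*M)^2,\qquad M''M''^*\le\Sigma^{-2}(MM^*)^2
\]
as quadratic forms. Comparing diagonal entries gives
\[
|M''|_*\le\Sigma^{-1}\big(|M^*M|_*+|MM^*|_*\big)\ll R^{kc-2}.
\]
Extend these matrices by zero and put $E''=S\circ\sum M''$ and $E'=S\circ K-E''$. By \eqref{eq:err},
\[
\|E'\|\ll R^{k\alpha-\eta'/2}+R^{k\alpha-1},\qquad|E''|_*\ll R^{kc-1}.
\]
This is $\mathsf P(c-1/k)$. The proofs of Propositions~\ref{prop:improve}, \ref{prop:model} and~\ref{prop:norm}, and hence of Theorems~\ref{thm:main} and~\ref{thm:fup}, are complete.\qed

\section{Sharpness for finite covers}\label{sec:sharp}

Suppose that Theorem~\ref{thm:sharp} fails for some $\sigma_0$ and $T_0$. We may assume $0<\sigma_0<\delta/2$. Fix $\sigma_1>\sigma_0$ and $\epsilon>0$ with $\sigma_1+2\epsilon<\delta/2$. Fix also a non-negative $\psi\in C_c^\infty((-1,2))$ equal to $1$ on $[0,1]$. For large $L$ put $T=e^{\epsilon L}$ and
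\[
S(\varrho)=\sum_\gamma\sum_{k\ge1}\frac{\ell(\gamma)\tr\varrho(\gamma^k)}{1-e^{-k\ell(\gamma)}}\,\psi(k\ell(\gamma)-L)\,e^{-iTk\ell(\gamma)},
\]
with $\gamma$ as in \eqref{eq:euler}. The next two lemmas contradict each other for large $L$, which proves the theorem.

\begin{lemma}
If $\varrho$ is unitary, of dimension $N$ and with finite image, then $|S(\varrho)|\ll Ne^{(\sigma_1+2\epsilon)L}$.
\end{lemma}

\begin{proof}
Each irreducible constituent of $\varrho$ occurs in the permutation representation on $\Gamma/\ker\varrho$. By \S\ref{sec:zeta} and our assumption, $Z(s,\varrho)\ne0$ for $\re s>\sigma_0$ and $|\im s|>T_0$. We have $|\log Z(s,\varrho)|\ll N$ on $\re s=2$. So \eqref{eq:growth} and the Borel--Carath\'eodory inequality give $|Z'/Z|\ll NT^2$ for $\sigma_1\le\re s\le2$ and $|\im s-T|\le T/2$. By \eqref{eq:euler},
\[
S(\varrho)=\frac1{2\pi i}\int_{\re s=2}\frac{Z'}Z(s,\varrho)F(s)\,ds,\qquad F(s)=\int\psi(v-L)e^{(s-iT)v}\,dv.
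\]
For every $j$ we have $|F(s)|\ll e^{L\re s}(1+|\im s-T|)^{-j}$. Moving the part $|\im s-T|\le T/2$ of the contour to $\re s=\sigma_1$ gives $|S(\varrho)|\ll NT^2(e^{\sigma_1L}+e^{2L}T^{-j})$. Take $j\ge2/\epsilon$.
\end{proof}

\begin{lemma}
There is a unitary representation $\varrho$ with finite image and dimension $O(L^2)$ such that $|S(\varrho)|^2\gg e^{\delta L}/L$.
\end{lemma}

\begin{proof}
Represent each primitive class by one cyclically reduced word $\bw$. By the prime geodesic theorem \cite[Chapter~14]{Bor16}, there are $\gg e^{\delta L}/L$ such words with $L\le\ell(\gamma_\bw)\le L+1$. They have length $\asymp L$.

\emph{Step 1: a graph with many isolated cycles.} Let $k_0$ be a large constant. For each of these words, let $H_\bw$ be the $k_0$-neighborhood of the unique cycle in the Schreier graph of $\langle\gamma_\bw\rangle\backslash\Gamma$. It is a labelled cycle with trees attached, and has $v=O(L)$ vertices and $v$ edges. Choose $N=O(L^2)$ with $N\ge v^2$ for all $\bw$. Let $G$ be the Schreier graph of $m$ independent uniformly random permutations of $N$ points. The expected number of injective label-preserving maps $H_\bw\to G$ is at least
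\[
N(N-1)\cdots(N-v+1)\,N^{-v}\ge1/2.
\]
So we can fix $G$ admitting $\gg e^{\delta L}/L$ such maps in total. Call the images of the cycles \emph{good}. Since the words $\bw$ are not proper powers, distinct maps give distinct oriented cycles.

\emph{Step 2: good cycles are determined by homology.} For a cyclically reduced closed walk $c$ in $G$, let $\ell(c)$ be the translation length of the word it reads. We claim that if $c$ is good, $c'$ is homologous to $c$ and $\ell(c')<L+3$, then $c'$ is a rotation of $c$.

This is clear if $c'$ uses only edges of $c$. Otherwise $c'$ consists of $e\ge1$ arcs along $c$, alternating with $e$ excursions that use no edge of $c$. Each excursion has at least $k_0$ edges, by the definition of $H_\bw$. The arcs cover $c$, because $c'$ is homologous to $c$. Give a word $\ba$ the weight $-\log\Up_\ba$. By Lemma~\ref{lem:words}, the weight is additive up to $O(1)$, invariant under inversion, and at least $|\ba|\log(1/\theta)-O(1)$. For a cyclically reduced word it equals the translation length up to $O(1)$, by \eqref{eq:mobius} at the attracting fixed point. Cut $c$ at the endpoints of the arcs. This gives at most $2e$ pieces, each contained in an arc or its reverse. So the total weight of the arcs is at least $\ell(c)-O(e)$, and
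\[
\ell(c')\ge\ell(c)+e\big(k_0\log(1/\theta)-O(1)\big)\ge L+3
\]
if $k_0$ is large enough. This proves the claim.

\emph{Step 3: random phases.} Attach to the edges of $G$ independent uniformly random $Q$-th roots of unity. Inserting them in the permutation matrices defines a unitary representation $\varrho$ of dimension $N$ with finite image. The trace of a word is the sum, over the closed walks reading it, of the product of the phases along the walk, with inverses on edges crossed backwards. This product depends only on the homology class of the walk. For large $Q$, the products belonging to the finitely many classes that occur in $S(\varrho)$ are orthonormal random variables.

By Step~2, and since $\bw$ is not a proper power, the class of a good cycle arises from exactly one walk in $S(\varrho)$. Its coefficient has modulus at least $1$, and distinct good cycles have distinct classes. Therefore $\mathbb E|S(\varrho)|^2\gg e^{\delta L}/L$, and some choice of phases gives the lemma.
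\end{proof}

\end{document}
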